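# The linear Boltzmann equation for an electron in a phonon field beyond the kinetic time scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős derived the linear Boltzmann equation for an electron coupled with strength $\lambda$ to a phonon field, for times of order $\lambda^{-2}$. For optical phonons in $d\ge3$ we prove that the equation stays valid up to times $\lambda^{-3}$, with an error $\lambda+\lambda^3t$, both up to logarithmic factors. An example at zero temperature shows that this time scale is optimal in $d=3$. As a consequence we obtain momentum relaxation and diffusion for an electron of fixed mass. For general phonon dispersion laws we obtain a rate of convergence, and we show that the equation describes every bounded kinetic time interval up to times almost $\lambda^{-7/3}$. The proof uses no graph expansion.

## 1. Introduction

An electron in a crystal changes its momentum by emitting and absorbing phonons. If the coupling constant $\lambda$ is small, these collisions are separated by times of order $\lambda^{-2}$. The natural variables are therefore
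$$(X,T)=(\varepsilon x,\varepsilon t),\qquad \varepsilon=\lambda^2 .$$
In these variables the phase space density is expected to solve
$$\partial_TF_T+\nabla e(V)\cdot\nabla_XF_T=\int\big[\sigma(V,U)F_T(X,U)-\sigma(U,V)F_T(X,V)\big]dU .\tag{1.1}$$

Erdős [E] proved this for fixed $T$ as $\lambda\to0$. In that limit the mean number of collisions stays bounded, while relaxation and diffusion require it to diverge. We ask how long (1.1) remains correct.

### 1.1 Definitions

Let $e$ and $\omega$ be the electron and phonon dispersion laws, and let $Q$ be the real, even form factor. The phonon occupation number is $\mathcal N(k)=(e^{\beta\omega(k)-\mu_0}-1)^{-1}$. We also allow zero temperature, $\mathcal N\equiv0$.

We work in infinite volume, in the Araki–Woods representation [AW]. A mode is a pair $u=(k,\sigma)\in\mathbb R^d\times\{\pm\}$, where $+$ records an emission and $-$ an absorption. Write $\int du=\sum_\sigma\int dk$ and
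$$\omega_u=\sigma\omega(k),\quad M(u)=Q(k)^2\Big(\mathcal N(k)+\frac{1+\sigma}2\Big),\quad g=\sqrt M,\quad \Phi(p,u)=e(p-k)+\omega_u .$$
Let $\mathcal F$ be the bosonic Fock space over $L^2(du)$, with vacuum $\Omega$. The Hamiltonian on $L^2(\mathbb R^d)\otimes\mathcal F$ is
$$H=e(-i\nabla)+\int\omega_u\,a_u^*a_u\,du+\lambda\int g(u)\big(e^{-ik\cdot x}a_u^*+e^{ik\cdot x}a_u\big)du .$$
It is essentially self-adjoint on the finite particle vectors in the domain of its free part. An initial electron density matrix $\gamma_0$, which may depend on $\lambda$, evolves into
$$\gamma_t=\mathrm{Tr}_{\mathcal F}\;e^{-itH}\big(\gamma_0\otimes|\Omega\rangle\langle\Omega|\big)e^{itH}.$$
This is the thermodynamic limit of the dynamics in [E], with factors of $2\pi$ absorbed in $Q$. Indeed, both fields are Gaussian with the same limiting covariance, and for fixed $\lambda,t$ the Dyson series converges uniformly in the volume.

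Let $W_T$ be the Wigner distribution of $\gamma_{T/\varepsilon}$ in the variables $(X,V)$. We test it by
$$\langle f,W_T\rangle_\zeta:=\int e^{-i\zeta\cdot X}f(V)W_T(X,V)\,dXdV=\int f(V)\,\hat\gamma_{T/\varepsilon}\big(V+\tfrac{\varepsilon\zeta}2,V-\tfrac{\varepsilon\zeta}2\big)dV .$$
This is bounded by $\|f\|_\infty$. For test functions, $\|f\|$ is the norm of $C^{1/2}(\mathbb R^d)$, the supremum plus the Hölder seminorm. Put
$$Kf(p)=2\pi\int M(u)\,\delta\big(e(p)-\Phi(p,u)\big)f(p-k)\,du,\qquad\sigma_0=K1,\qquad\mathcal L=K-\sigma_0-i\zeta\cdot\nabla e .$$
The collision kernel of [E] is given by $Kf(U)=\int\sigma(V,U)f(V)dV$. Let $F_T$ be the solution of (1.1) with $F_0=W_0$, so that $\langle f,F_T\rangle_\zeta=\langle e^{T\mathcal L}f,W_0\rangle_\zeta$.

### 1.2 Assumptions

Let $d\ge3$ and $\langle k\rangle=(1+k^2)^{1/2}$.

**(A1)** The functions $e,\omega\in C^2$ are even, $\omega\geq 0$, and $C_1^{-1}\le\mathrm{Hess}_k\Phi\le C_1$. We normalize $e(0)=0$.

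**(A2)** $|\nabla_k^jM|\le C_2\langle k\rangle^{-4d-24}$ for $j\le2$.

**(A3)** For each $\sigma$, the image of Lebesgue measure on any unit ball under $k\mapsto(\Phi(p_1,u),\Phi(p_2,u))$ has density at most $C_3/|p_1-p_2|$.

**(A4)** $\mathrm{Tr}(-\Delta\gamma_0)\le C_4$.

All four follow from the hypotheses of [E]. In particular, (A3) is the transversality condition of [E] for balls of one fixed radius. For $e(p)=p^2/2$ it follows from (A1), by slicing with hyperplanes orthogonal to $p_1-p_2$.

By the *standard model* we mean $e(p)=p^2/2$ with a constant $\omega>0$, that is, optical phonons. It satisfies (A1)–(A3) for any Schwartz form factor and any temperature.

### 1.3 Main theorem

Define the exponent $m$ as follows:

- $m=1$ for the standard model, and also whenever $\omega$ is constant and $Q(0)=0$;
- $m=2$ in the remaining cases with constant $\omega$;
- $m=3$ for nonconstant $\omega$.

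**Theorem 1.1.** *Assume (A1)–(A4) and $|\zeta|\le C_5$. There is a constant $C$ such that the following holds for all $\lambda\le1/3$, $T\ge0$ and $f\in C^{1/2}$.*

*(i) If $\omega$ is constant, then*
$$|\langle f,W_T-F_T\rangle_\zeta|\le C\lambda(1+T)^m|\log\lambda|^C\,\|f\| .$$

*(ii) For arbitrary $\omega$ and $0\le T_0\le T$,*
$$\big|\langle f,W_T\rangle_\zeta-\langle e^{(T-T_0)\mathcal L}f,W_{T_0}\rangle_\zeta\big|\le C\lambda(1+T)^m|\log\lambda|^C\,e^{C(T-T_0)}\|f\| .$$

For the standard model, (1.1) therefore holds for $t\le\lambda^{-3}|\log\lambda|^{-C-1}$. The power $-3$ cannot be improved.

**Theorem 1.2.** *Consider the standard model in $d=3$ at zero temperature. Let $Q$ be radial and nonzero at $|k|=\sqrt{2\omega}$. There are pure states $\gamma_0$ satisfying (A4), a fixed $f\in C_c^\infty$ and $c>0$ such that, uniformly in $T\ge0$,*
$$\langle f,F_T-W_T\rangle_0\ge1-e^{-c\lambda T}-o(1)\qquad(\lambda\to0).$$

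For constant $\omega>0$, equation (1.1) conserves $e(V)$ modulo $\omega$. Let $a(P)\in(0,\omega]$ be the residue of $e(P)$. Let $\pi_a$ be the probability measure proportional to
$$\sum_{j\ge0}\Big(\frac{\mathcal N}{\mathcal N+1}\Big)^j\delta\big(e(V)-a-j\omega\big)\,dV .$$
For $\mu_0=0$ this is the Maxwellian conditioned on the residue.

**Corollary 1.3.** *Consider the standard model with $\mathcal N>0$ and $Q(k)\ne0$ for $k\ne0$. Let $\gamma_0$ be independent of $\lambda$. There are positive definite matrices $D_a$ such that, for every $0<\kappa<1$, $\tau>0$, $\zeta\in\mathbb R^d$ and $f\in C^{1/2}$,*
$$\lim_{\lambda\to0}\langle f,W_{\lambda^{-\kappa}\tau}\rangle_{\lambda^{\kappa/2}\zeta}=\int dP\;\hat\gamma_0(P,P)\,e^{-\tau\,\zeta\cdot D_{a(P)}\zeta}\int f\,d\pi_{a(P)} .$$

Thus, on the scales $t\sim\lambda^{-2-\kappa}$ and $x\sim\lambda^{-2-\kappa/2}$, each residue class is in local equilibrium and its density solves a heat equation.

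*Remark 1.* Part (ii) with $T_0=0$ contains the theorem of [E]. It adds the rate $\sqrt\varepsilon$, up to logarithms, and extends the convergence to $T\le c|\log\lambda|$.

*Remark 2.* We know of no earlier derivation beyond the kinetic scale for this model. Decoherence in it was studied in [AE]. De Roeck and Fröhlich [DF] and De Roeck and Kupiainen [DK] proved diffusion for all times, but for a lattice particle with an internal spin and a mass of order $\lambda^{-2}$. Removing the large mass is posed as a problem in [DK].

*Remark 3.* For static random potentials the kinetic limit is due to Spohn [S1] and to Erdős and Yau [EY]. Diffusion at times $\lambda^{-2-\kappa}$ with small $\kappa$ was proved in [ESY], and by another method in [H]. Black, Drogin and Hernández [BDH] reached $\kappa<2/9$ on $\mathbb Z^3$ in a time averaged sense. Recent preprints on the lattice Anderson model go much further; see [YY] and the work discussed there. These results concern a classical, time independent potential.

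*Remark 4.* We use several known ideas. The approximate solution is a Weisskopf–Wigner cascade [WW], analogous to the renormalized non-repetition terms of [ESY]. Integrals with two denominators are the basic tool of [E] and [ESY]. Controlling the full resolvent below the scale $\lambda^2$ by perturbation theory at that scale is an idea of [BDH]. The splitting into a diagonal and an exchange part is familiar from the Fock space methods of [LQSY] and [CET]. What is new is a single quadratic form bound on the exchange part, valid for almost $\lambda^{-1}$ phonons, which replaces the classification of graphs.

*Remark 5.* For nonconstant $\omega$ we have not removed the exponential factor in (ii). It comes only from the Hölder norm of the solution of the classical equation. We do not claim that $m=2$ or $m=3$ is sharp, nor that $\lambda^{-3}$ is optimal at a fixed positive temperature.

*Convention.* Constants depend on $d$ and $C_1,\dots,C_5$, and on $\omega$ in the standard model. Put $\ell=|\log\lambda|$. We write $A\lesssim B$ for $A\le C\ell^CB$, and $A\asymp B$ if the ratio is bounded above and below by positive constants.

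## 2. Structure of the proof

Fix $T$ and set
$$t=T/\varepsilon,\qquad n=1+T,\qquad\eta=\varepsilon/n,\qquad N=\lceil n\ell^2\rceil,\qquad\delta=\lambda n^{m-1}.$$
Let $\Lambda=1$ if $\omega$ is constant and $\Lambda=n$ otherwise, so that $\Lambda\lambda\le\delta$. We may assume that $\lambda$ is small and that
$$n\delta\le\ell^{-C_0}\tag{2.1}$$
for a large $C_0$, since otherwise Theorem 1.1 is trivial. Then $\eta\ge\lambda^3$ and $N\le\lambda^{-1}$.

Total momentum is conserved. For total momentum $P$ and a configuration $S=(u_1,\dots,u_j)$, put
$$p_S=P-\sum_ik_i,\qquad\omega_S=\sum_i\omega_{u_i},\qquad h(S)=e(p_S)+\omega_S .$$
We write $S+u$ for $S$ with the mode $u$ added. The fiber Hamiltonian on $\mathcal F$ is $H(P)=h+\lambda(a+a^*)$, where $a^*=\int g(u)a_u^*du$.

Define the self-energy
$$\Sigma(p)=\int\frac{M(u)\,du}{e(p)+i\varepsilon-\Phi(p,u)} .$$
It acts on $\mathcal F$ as multiplication by $\Sigma(p_S)$. The *ladder* $\Psi=(\Psi_0,\dots,\Psi_N)$, with $\Psi_j$ in the $j$-phonon sector, is the solution of
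$$i\partial_s\Psi_j=(h+\varepsilon\Sigma)\Psi_j+\lambda a^*\Psi_{j-1},\qquad\Psi(0)=\Omega,\qquad\Psi_{-1}=0 .\tag{2.2}$$

**Proposition 2.1.** *For all $P$ and $0\le s\le t$ we have $\|e^{-isH(P)}\Omega-\Psi(s)\|\lesssim n\delta$.*

Let $\xi=\varepsilon\zeta$. A superscript $\pm$ refers to the fiber $P\pm\xi/2$, while $p_S$ always refers to $P$. Put $f_\tau=e^{(T-\tau)\mathcal L}f$ and $t_0=T_0/\varepsilon$. In case (i) of the theorem let $T_0=0$ and $L=\|f\|$. In case (ii) let $L=e^{C(T-T_0)}\|f\|$ with $C$ large.

**Proposition 2.2.** *For $|P|\le\lambda^{-1}$,*
$$\big|\langle\Psi^-(t),f(p_S)\Psi^+(t)\rangle-\langle\Psi^-(t_0),f_{T_0}(p_S)\Psi^+(t_0)\rangle\big|\lesssim Ln\delta .$$

*Proof of Theorem 1.1.* The fiber decomposition gives
$$\langle f,W_T\rangle_\zeta=\int dP\;\hat\gamma_0\big(P+\tfrac\xi2,P-\tfrac\xi2\big)\,\big\langle e^{-itH(P-\xi/2)}\Omega,\;f(p_S)\,e^{-itH(P+\xi/2)}\Omega\big\rangle .$$
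The first factor has $L^1$ norm at most one. By (A4), its mass on $|P|>\lambda^{-1}$ is $O(\lambda^2)$. Since $\|f_\tau\|_\infty\le\|f\|_\infty$, the two propositions give the result. $\square$

## 3. Estimates of one-phonon integrals

Define
$$R(\alpha,p)=\frac1{\alpha+i\eta-e(p)-\varepsilon\Sigma(p)},\qquad R^\sharp=1+|R|,\qquad w(x)=\varepsilon+\min\{|x|,|x|^{1/2}\}.$$
The function $w$ is subadditive. Clearly $\mathrm{Im}\,\Sigma\le0$, and we show below that $\Sigma$ is bounded. Hence, with $w=w(\alpha-e(p))$,
$$w^{-1}\le CR^\sharp,\qquad w|R|^2\le C(w^{-1}+\varepsilon|R|^2),\qquad\int\frac{|R|^2}{R^\sharp}\,d\alpha\le C\ell .\tag{3.1}$$

### 3.1 Polar coordinates

Fix $p$. For each $\sigma$, let $k_*$ be the minimizer of $\Phi(p,\cdot)$ and $x_*$ the minimum. Write $k=k_*-r\vartheta$ with $|\vartheta|=1$, and use the coordinates $x=\Phi(p,u)$ and $\nu=(\vartheta,\sigma)$. We call a set of constant $\nu$ a *ray*.

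We have $du=J\,dx\,d\nu$ with $J=r^{d-1}/\partial_r\Phi$. By (A1), $\partial_r^2\Phi\asymp1$, $\partial_r\Phi\asymp r$ and $x-x_*\asymp r^2$. Two points on one ray therefore satisfy
$$|k-k'|\le C\min\{|x-x'|/r,\ |x-x'|^{1/2}\}.\tag{3.2}$$

Put $\chi(k)=\langle k\rangle^{-2d-4}$ and $\Gamma(\nu)=\sup_r\langle k\rangle^{-d-1}\langle r\rangle^{d-1}$. The supremum is at most a constant times the integral over $r$, so $\int\Gamma d\nu\le C$ uniformly in $p$. Moreover,
$$\chi J\le C\,\Gamma\,r\langle r\rangle^{-2}\langle k\rangle^{-2}.$$
Let $A(u)$ satisfy $|A|+|\nabla A|\le C\chi$. Set $\mu(x,\nu)=AJ$ for $x>x_*$ and $\mu=0$ otherwise. Since $|\partial_r\log J|\le C/r$,
$$|\mu|\le\frac{C\Gamma r}{\langle r\rangle^2},\qquad|\partial_x\mu|\le\frac{C\Gamma}{r\langle r\rangle\langle k\rangle^2},\qquad\int|\mu|\,dx\le C\Gamma .\tag{3.3}$$

Thus $\mu$ has $C^{1/2}$ norm at most $C\Gamma$ in $x$. By the Plemelj–Privalov theorem the same is true, on the closed upper half plane, of
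$$\mathcal C(z,\nu)=\int\frac{\mu(x,\nu)}{z-x}\,dx .$$
Also $|\partial_z\mathcal C|\le C\Gamma(\mathrm{Im}\,z)^{-1/2}$, and $\mathrm{Im}\,\mathcal C=-\pi\mu$ on the real axis. For $A=M$ we write $\mu_p$ and $\mathcal C_p$. The first bound in (3.3) gives
$$\int\frac{M(u)\,du}{w(\alpha-\Phi(p,u))}\le C\ell .\tag{3.4}$$

**Lemma 3.1.** *We have $|\Sigma|\le C$, $|\nabla\Sigma|\le C/\lambda$ and $-2\,\mathrm{Im}\,\Sigma=\sigma_0+O(\lambda)$. Moreover, $\|Kf\|\le C\|f\|$ and $\|e^{\tau\mathcal L}f\|\le Ce^{C\tau}\|f\|$. If $\omega$ is constant, then*
$$\int|\mu_p(x,\nu)-\mu_{p'}(x',\nu)|\,d\nu\le C\big(|p-p'|+|x-x'|^{1/2}\big),\qquad|\Sigma(p)-\Sigma(0)|\le C|p| .\tag{3.5}$$

*Proof.* We have $\Sigma(p)=\int\mathcal C_p(e(p)+i\varepsilon,\nu)d\nu$, which gives the first and third claims. The gradient $\nabla\Sigma$ is the same integral of $\partial_z\mathcal C$, for the amplitude $A_1=M\,(\nabla e(p)-\nabla e(p-k))$. This gives the second.

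For $\varphi\in C^{1/2}$ consider
$$I_A(p,x)=\int A(u)\varphi(k)\,\delta\big(x+e(p)-\Phi(p,u)\big)du .$$
By (3.2) and (3.3), its $C^{1/2}$ norm in $x$ is at most $C\|\varphi\|$. Mollify $I_M$ in $x$ on the scale $\rho=|p-p'|$. This changes it by $O(\rho^{1/2})\|\varphi\|$. The $p$-gradient of the mollified function is the $x$-derivative of the mollified $I_{A_1}$, which is $O(\rho^{-1/2})\|\varphi\|$. Hence $I_M(\cdot,0)$ has $C^{1/2}$ norm at most $C\|\varphi\|$.

Take $\varphi=f(p-\cdot)$, and note that replacing it by $f(p'-\cdot)$ costs $C\rho^{1/2}\|f\|$. This proves the bound on $K$. The bound on $e^{\tau\mathcal L}$ follows from Duhamel's formula around $e^{-i\tau\zeta\cdot\nabla e}$ and Gronwall's inequality.

For constant $\omega$ we have $p-k=r\vartheta$, and $r$ and $J$ are functions of $(x,\nu)$ alone. Thus $p$ enters $\mu_p$ only through $M(p-r\vartheta,\sigma)$. The bounds on $\mu$ and $\mathcal C$ for $A=M$ and $A=\nabla M$ now give (3.5). $\square$

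### 3.2 One denominator

**Lemma 3.2.** *Let $|p'-p|\le C\varepsilon$ and $R=R(\alpha-\omega_u,p'-k)$. On each ray of the coordinates belonging to $p$,*
$$\int\chi\,(1+r^{-1})R^\sharp\,J\,dx\lesssim\Lambda\Gamma(\nu),\tag{3.6}$$
$$\Big|\int\mu_pR\,dx-\mathcal C_p(e(p),\nu)\Big|\lesssim\Gamma(\nu)\big(\Lambda\lambda+\min\{1,|\alpha-e(p')|\}^{1/2}\big).\tag{3.7}$$

*Proof.* Write $R=(\theta+i\eta-x-\varepsilon s(k))^{-1}$, where $\theta=\alpha-e(p')+e(p)$ and
$$s(k)=\Sigma(p'-k)+\varepsilon^{-1}\big[e(p'-k)-e(p-k)-e(p')+e(p)\big].$$
Then $|s|\le C\langle k\rangle$ and $|\nabla s|\le C/\lambda$. If $p'=p$, then $s$ is bounded.

We first remove $s$ from the denominator. For nonconstant $\omega$ we simply use
$$|R|\le\frac{Cn(1+|s|)}{|\theta-x|+\eta}.\tag{3.8}$$
For constant $\omega$, (3.5) gives $|s(k)-s(k_*)|\le C(r+\varepsilon)$. With a large constant $C'$, put
$$y=x+\varepsilon\,\mathrm{Re}\,(s(k)-s(k_*))\quad\text{for }r\ge C'\lambda,\qquad y=x\quad\text{for }r<C'\lambda .$$
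In the first region $dy/dx=1+O(\lambda/r)\in[\frac12,2]$. In the second, $\varepsilon|s(k)-s(k_*)|\le C\lambda^3\le C\eta$. Let $k'$ be the point of the ray with coordinate $y$, and let $\theta'=\theta-\varepsilon\,\mathrm{Re}\,s(k_*)$. On each region the map $k\mapsto k'$ is injective, and
$$|R|\le\frac C{|\theta'-y|+\eta},\qquad|k'-k|\le C\varepsilon,\qquad dk\asymp dk' .\tag{3.9}$$

Now $\langle k\rangle\chi(1+r^{-1})J\le C\Gamma\langle x-x_*\rangle^{-1/2}$. So (3.8) or (3.9) gives (3.6) with $|R|$ in place of $R^\sharp$. The remaining term is $\int\chi(r^{d-1}+r^{d-2})dr\le C\Gamma$.

For (3.7) put $z=\theta+i\eta$. Integration by parts gives
$$\int\mu_pR\,dx-\mathcal C_p(z,\nu)=-\int\mu_p\,\varepsilon\,\partial_xs\;R\,dx+\int\partial_x\mu_p\,\log\frac{z-x-\varepsilon s}{z-x}\,dx .$$
Since $\varepsilon|\partial_xs|\le C\lambda/r$, the first term is $\lesssim\lambda\Lambda\Gamma$ by (3.6). The logarithm is $\lesssim\langle k\rangle^2\varepsilon/(|\theta-x|+\varepsilon)$, as one sees by treating $|\theta-x|\ge C\varepsilon\langle k\rangle$ and its complement separately. By (3.3) the second term is
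$$\lesssim\Gamma\varepsilon\int_{x_*}^\infty\frac{dx}{(x-x_*)^{1/2}(|\theta-x|+\varepsilon)}\lesssim\Gamma\lambda .$$
Finally, use the $C^{1/2}$ bound on $\mathcal C_p$ to replace $z$ by $e(p)$. $\square$

### 3.3 Two denominators

Put $Z(k)=1+(|k|+\varepsilon)^{-1}$. Let $k_\perp$ denote the orthogonal projection of $k$ onto a given hyperplane through the origin.

**Lemma 3.3.** *Let $R=R(\alpha_1-\omega_u,p_1-k)$, $w=w(\alpha_2-\Phi(p_2,u))$ and $D=p_2-p_1$. Then*
$$\int\chi R^\sharp Z(k_\perp)\,du\lesssim\Lambda,\tag{3.10}$$
$$\int\chi R^\sharp w^{-1}du\lesssim\Lambda\langle D\rangle Z(D).\tag{3.11}$$
*In the standard model, if $\alpha_2\ge\omega+1$ and $|(p_2)_\perp|\le C\varepsilon$, then*
$$\int\chi R^\sharp w^{-1}Z(k_\perp)\,du\lesssim\langle D\rangle Z(D_\perp).\tag{3.12}$$

*Proof.* Write $\Phi_i=\Phi(p_i,\cdot)$ and apply (3.8) or (3.9) with $p=p'=p_1$. The substitution $k\mapsto k'$ changes $\chi$ and $Z$ by bounded factors. It changes $\Phi_2$ by $O(\varepsilon\langle D\rangle)$, because $|y-x|\le C\varepsilon$ and $|\nabla(\Phi_2-\Phi_1)|\le C|D|$. So it changes $w$ by a factor at most $C\langle D\rangle$.

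After this step, $R^\sharp$ and $w^{-1}$ are replaced by functions of $\Phi_1$ and $\Phi_2$. Each is bounded, apart from a peak of integral $O(\ell)$ within distance $1/2$ of its singularity. It therefore suffices to prove the estimates with $\delta(x_1-\Phi_1)$ and $\delta(x_2-\Phi_2)$ in place of the two factors, and without $\Lambda$ and $\langle D\rangle$. Terms in which one factor is bounded reduce to the first estimate.

The surface $\Phi_1=x_1$ is convex. Its diameter is $\asymp r$, and $|\nabla\Phi_1|\ge cr$ on it. Consider its part in a unit ball with $|k_\perp|\le\rho\le1$. Since the area of convex surfaces is monotone under inclusion, this part has area at most $C\rho\min\{r,1\}$. Summing over dyadic $\rho$ and over unit balls gives (3.10).

If $|D|\le\varepsilon$, then (3.11) follows from $w\ge\varepsilon$ and (3.10). Otherwise it follows from (A3).

For (3.12) we may similarly assume $|D_\perp|>\varepsilon$. Put $U=p_2-k$, so that $Z(k_\perp)\asymp Z(U_\perp)$. The two delta functions restrict $U$ to a sphere $U=U_0+\rho\vartheta'$, where $U_0$ is parallel to $D$ and $\vartheta'$ is a unit vector orthogonal to $D$. The measure on it is $|D|^{-1}\rho^{d-3}d\vartheta'$. The condition on $\alpha_2$ gives $|U|\ge1$. With $\tau=|D_\perp|/|D|$ we must show
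$$\int\chi\,Z(U_\perp)\,\rho^{d-3}d\vartheta'\lesssim\tau^{-1}.$$

If $\rho\le\tau/4$, then $|U_0|\ge1/2$ and $|U_\perp|\ge\tau/4$, and the bound follows. Otherwise choose a unit vector $\mathbf a$ in the hyperplane, orthogonal to $D$. Then $|U_\perp|\ge\rho|\vartheta'\cdot\mathbf a|$.

For $\rho\le1$, direct integration gives $\lesssim\rho^{-1}$. For $\rho\ge1$, the measure $\rho^{d-3}d\vartheta'$ is $\rho^{-1}$ times area, and the part of the sphere in a unit ball with $|U\cdot\mathbf a|\le\rho'$ has area at most $C\rho'$. So we again get $\lesssim\rho^{-1}$. In both cases $\rho^{-1}\le4/\tau$. $\square$

The next lemma supplies the weights for Schur's test.

**Lemma 3.4.** *For every $p$ and $\alpha$ there is a function $b=b_{p,\alpha}\ge1$ on $\mathbb R^d$ with the following property. Let $|p_1-p|+|p_2-p|\le C\varepsilon$ and $|\alpha_2-\alpha|\le1$. In the standard model assume also $|\alpha_1-\alpha_2|\le\omega/2$. Then for every mode $v=(q,\sigma')$,*
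$$\varepsilon N\int M(u)\,b(k)\,\frac{R^\sharp(\alpha_1-\omega_v-\omega_u,\ p_1-q-k)}{w(\alpha_2-\Phi(p_2,u))}\,du\lesssim\delta\,b(q).$$

*Proof.* We apply Lemma 3.3 with $D=q+O(\varepsilon)$.

For $m\ge2$ take $b=\langle k\rangle(1+\lambda Z(k))$. Use (3.11) for the first summand, and (3.10) with $w\ge\varepsilon$ for the second. The integral is $\lesssim\Lambda\lambda^{-1}b(q)$, and $\varepsilon n\Lambda/\lambda=\delta$.

For $m=1$ we have $\varepsilon N\le\delta$, so it suffices to show that the integral is $\lesssim b(q)$. If $Q(0)=0$, take $b=\langle k\rangle Z(k)$. Then $Mb\le C\chi$ and (3.11) applies.

In the standard model with $\alpha\ge\omega+2$, take $b=\langle k\rangle Z(k_\perp)$ for a hyperplane orthogonal to $p$, and use (3.12).

In the standard model with $\alpha<\omega+2$, take $b=\langle k\rangle$. For $|q|\ge c$ use (3.11). For $|q|<c$, with $c$ small, the two denominators cannot both be small. Indeed, if $|\alpha_2-\Phi(p_2,u)|\le\omega/8$, then $|p_2-k|\le C$ and
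$$|\alpha_1-\omega_v-\omega_u-e(p_1-q-k)|\ge\omega-\frac\omega2-\frac\omega8-C(c+\varepsilon)\ge\frac\omega4 .$$
So one of the two factors is bounded, and (3.1) and (3.10) finish the proof. $\square$

## 4. A priori bounds and the error term

Fix $P$. For $E\in\mathbb R$ put
$$R_E(S)=R(E-\omega_S,p_S),\qquad w_E(S)=w(E-h(S)),\qquad\mathcal W_E(S)=w_E(S)+w_E(\emptyset).$$
We use the Laplace transform $\hat\varphi(E)=-i\int_0^\infty e^{i(E+i\eta)s}\varphi(s)ds$. Since $\eta t\le1$,
$$\int_0^t|\varphi|^2ds\le C\int|\hat\varphi|^2dE,\qquad\sup_{s\le t}|\varphi(s)|\le C\int|\hat\varphi|\,dE .\tag{4.1}$$
Equation (2.2) becomes $\hat\Psi_0=R_E(\emptyset)$ and $\hat\Psi_{j+1}=\lambda R_Ea^*\hat\Psi_j$.

For $|S|<N$ we also define the amplitude $\psi(S,u)$, in which the last mode is distinguished, by
$$\hat\psi(S,u)=\lambda g(u)R_E(S+u)\hat\Psi(S).$$
Then $\Psi_{j+1}(S)=(j+1)^{-1/2}\sum_{u\in S}\psi(S-u,u)$. Norms of $\psi$ are taken in $L^2(dS\,du)$ and summed over the sectors. Weights acting on $\psi$ are evaluated at $S+u$.

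### 4.1 The exchange term

Let $Y$ be a symmetric multiplication operator. On the $j$-phonon sector $aYa^*=Y^{\rm diag}+Y^{\rm ex}$, where $Y^{\rm diag}(S)=\int M(u)Y(S+u)du$ and
$$\langle\Theta,Y^{\rm ex}\Theta'\rangle=j\int g(u)g(v)\,Y(S+u+v)\,\overline{\Theta(S+u)}\,\Theta'(S+v)\;dS\,du\,dv .$$
In the last formula $|S|=j-1$. The exchange part vanishes for $j=0$.

**Lemma 4.1.** *If $|Y|\le CR_E^\sharp$ and $j\le2N$, then*
$$\varepsilon|\langle\Theta,Y^{\rm ex}\Theta'\rangle|\lesssim\delta\,\|w_E^{1/2}\Theta\|\,\|w_E^{1/2}\Theta'\| .$$

*Proof.* For fixed $S$ let $y(u)=b_{p_S,E-\omega_S}(k)/w_E(S+u)$. Apply the Schwarz inequality, with the measure $|Y|\,dS\,du\,dv$, to the factors
$$g(u)\,|\Theta'(S+v)|\sqrt{y(u)/y(v)}\qquad\text{and}\qquad g(v)\,|\Theta(S+u)|\sqrt{y(v)/y(u)} .$$
Integrate the square of the first over $u$ and the square of the second over $v$, using Lemma 3.4. $\square$

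For $j<N$ define the residual $\mathcal R_j=\lambda a\Psi_{j+1}-\varepsilon\Sigma\Psi_j$. Then $\hat{\mathcal R}_j=\varepsilon(aR_Ea^*-\Sigma)\hat\Psi_j$. By (3.7),
$$|R_E^{\rm diag}-\Sigma|\lesssim\delta+\min\{1,|E-h|\}^{1/2}\le2\delta\,w_E/\varepsilon .\tag{4.2}$$
Together with Lemma 4.1 this gives
$$\|w_E^{-1/2}\hat{\mathcal R}_j\|\lesssim\delta\,\|w_E^{1/2}\hat\Psi_j\| .\tag{4.3}$$

### 4.2 Bounds on the ladder

**Lemma 4.2.** *For $\varphi=\Psi$ and for $\varphi=\psi$,*
$$\int\|\hat\varphi\|^2dE\lesssim\eta^{-1},\qquad\int\|\mathcal W_E^{1/2}\hat\varphi\|^2dE\lesssim n .$$
*Moreover, $\int\|\hat\Psi_N\|^2dE\le\lambda^{20}$.*

*Proof.* Fix $E$ and put
$$Y_j=\|\hat\Psi_j\|^2,\qquad X_j=\|w_E^{1/2}\hat\Psi_j\|^2,\qquad I_j=-\varepsilon\langle\hat\Psi_j,\mathrm{Im}\,\Sigma\;\hat\Psi_j\rangle\in[0,C\varepsilon Y_j].$$
For a small $c>0$ let $\mathbf Y=\sum_{j=0}^Ne^{cj/n}Y_j$ and $\mathbf X=\sum_{j=1}^Ne^{cj/n}X_j$. By (3.1), (3.4) and Lemma 4.1,
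$$X_{j+1}\le C\varepsilon\langle\hat\Psi_j,a\,w_E^{-1}a^*\hat\Psi_j\rangle+C\varepsilon Y_{j+1}\lesssim\varepsilon Y_j+\varepsilon Y_{j+1}+\delta X_j\mathbf 1_{j\ge1}.$$
By (2.1) it follows that $\mathbf X\lesssim\varepsilon\mathbf Y$.

Pair the equation $(E+i\eta-h-\varepsilon\Sigma)\hat\Psi_{j+1}=\lambda a^*\hat\Psi_j$ with $\hat\Psi_{j+1}$ and take imaginary parts. This gives the flux identities
$$\eta Y_{j+1}+I_{j+1}=I_j+\mathrm{Im}\langle\hat{\mathcal R}_j,\hat\Psi_j\rangle,\qquad\eta Y_0+I_0=|\mathrm{Im}\,R_E(\emptyset)| .$$
Sum them with the exponential weights and use (4.3) for $j\ge1$:
$$\eta\mathbf Y\le|\mathrm{Im}\,R_E(\emptyset)|+2|\langle\hat{\mathcal R}_0,\hat\Psi_0\rangle|+\big(Cc+C\ell^Cn\delta\big)\eta\mathbf Y .$$
The last term can be absorbed into the left side.

By (4.2), the middle term is $\lesssim\varepsilon\delta Y_0\le\eta Y_0\le|\mathrm{Im}\,R_E(\emptyset)|$ when $|E-e(P)|\le C\varepsilon$. For all other $E$ it is $\lesssim\varepsilon|E-e(P)|^{-2}$. Hence
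$$\eta\mathbf Y\lesssim\varrho(E):=|\mathrm{Im}\,R_E(\emptyset)|+\frac\varepsilon{(|E-e(P)|+\varepsilon)^2}.$$
Direct integration gives $\int\varrho\,dE\le C$, $\int w_E(\emptyset)\varrho\,dE\lesssim\varepsilon$ and $\int X_0\,dE\lesssim n$. This proves both bounds for $\Psi$. The bound on $\Psi_N$ follows from $e^{-cN/n}\le e^{-c\ell^2}$.

The squared norm of $\hat\psi$ on $|S|=j$ equals $Y_{j+1}-\varepsilon\langle\hat\Psi_j,(|R_E|^2)^{\rm ex}\hat\Psi_j\rangle$. Since $|R_E|^2\le|R_E|/\eta$, Lemma 4.1 gives
$$\|\hat\psi\|^2\lesssim\mathbf Y+\delta\mathbf X/\eta\lesssim\mathbf Y .$$
Then (3.1) and (3.4) give $\|w_E^{1/2}\hat\psi\|^2\lesssim\varepsilon\mathbf Y$. The bounds for $\psi$ follow. $\square$

### 4.3 Bound on the full resolvent

Let $\Pi_j$ be the projection onto states with at most $j$ phonons.

**Lemma 4.3.** *Let $\|\varphi\|=1$ and $\Theta_E=(E-i\eta-H(P))^{-1}\varphi$. Then $\int\|w_E^{1/2}\Pi_N\Theta_E\|^2dE\lesssim n$.*

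*Proof.* Put $\gamma=\varepsilon\ell^2$, $\tilde w=w_E+\gamma$ and $\tilde R=(E-i\gamma-h)^{-1}$. Then $|\tilde R|\le3/\tilde w$. By (3.4) and Lemma 4.1,
$$\|\lambda\,\tilde w^{-1/2}a^*\tilde w^{-1/2}\Pi_{2N}\|^2\le C\varepsilon\ell/\gamma+C\ell^C\delta\le12^{-2}.$$
In each sector we have the identity
$$\Theta_E=\tilde R\big[\varphi-i(\gamma-\eta)\Theta_E+\lambda(a+a^*)\Theta_E\big].$$

Let $x_j=\|\tilde w^{1/2}\Pi_j\Theta_E\|$ and $A_E=\|\tilde w^{1/2}\tilde R\varphi\|+3\gamma^{1/2}\|\Theta_E\|$. The identity gives
$$x_j\le A_E+\tfrac12x_{j+1}\qquad(j<2N).$$
Combined with the usual bounds on $a$ and $a^*$, it also gives $x_{2N}\le A_E+CN^{1/2}\|\Theta_E\|$. Since $N\ge\ell^2$, iteration yields $x_N\le CA_E$.

Finally, the spectral theorem gives $\int\|\tilde w^{1/2}\tilde R\varphi\|^2dE\le C\ell$ and $\int\|\Theta_E\|^2dE=\pi/\eta$. $\square$

*Proof of Proposition 2.1.* The ladder satisfies $i\partial_s\Psi=H(P)\Psi-\mathcal R-\mathcal R'$, where
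$$\mathcal R=\sum_{j<N}\mathcal R_j,\qquad\mathcal R'=(\lambda a^*-\varepsilon\Sigma)\Psi_N .$$
For a unit vector $\varphi$, Duhamel's formula and Plancherel's theorem give
$$|\langle\varphi,\Psi(s)-e^{-isH(P)}\Omega\rangle|\le C\int|\langle\Theta_E,\hat{\mathcal R}+\hat{\mathcal R}'\rangle|\,dE .$$
By Lemma 4.3, (4.3) and Lemma 4.2, the contribution of $\mathcal R$ is $\lesssim\sqrt n\cdot\delta\sqrt n$. The contribution of $\mathcal R'$ is at most $C\eta^{-1/2}\lambda^{10}$. $\square$

## 5. The Wigner transform of the ladder

We now prove Proposition 2.2. Given $S$, we use the polar coordinates belonging to $p_S$ for the next mode $u$. Put
$$\Delta(S)=h(S)-h(\emptyset),\qquad\Delta^\pm(S)=h^\pm(S)-h^\pm(\emptyset).$$
Then $w(\Delta^\pm)\le\mathcal W^\pm_E$ for every $E$, and
$$\Delta^++\Delta^-=2\Delta+O(\varepsilon^2),\qquad\Delta^\pm=\Delta+O(\varepsilon|p_S-P|).\tag{5.1}$$
By Lemma 3.1,
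$$\tilde c(S):=\frac i\varepsilon(h^+-h^-)+i\Sigma^+-i\overline{\Sigma^-}=i\zeta\cdot\nabla e(p_S)+\sigma_0(p_S)+O(\lambda).\tag{5.2}$$

### 5.1 An estimate at fixed time

Put $\varkappa=\langle k\rangle^3(1+r^{-1})$ and define $\mathfrak d^\pm\ge\lambda$ by
$$\mathfrak d^\pm(S,u)^2=\varkappa\min\big\{1,\ \varepsilon+|h^\pm(S+u)-h^\pm(S)|+|\Delta^\pm(S+u)|\big\}.$$

**Lemma 5.1.** *For $s\le t$ we have $\big\langle|\psi^-(s)|,(\mathfrak d^++\mathfrak d^-)|\psi^+(s)|\big\rangle\lesssim\lambda\Lambda n$.*

*Proof.* Drop the sign, and write $R=R_E(S+u)$ and $\mathcal W=\mathcal W_E(S)$. For every $E$ we have $\mathfrak d^2\le C\varkappa(\mathcal W+1/R^\sharp)$. By (4.1), (3.1) and the Schwarz inequality,
$$\mathfrak d^2|\psi(S,u;s)|^2\lesssim\varepsilon M\varkappa\Big[\int R^\sharp\,\mathcal W|\hat\Psi(S)|^2dE+\int\mathcal W|\hat\Psi(S)|^2dE\int\frac{|R|^2\,dE}{R^\sharp\,w_E(\emptyset)}\Big].$$
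By (3.6), $\int M\varkappa R^\sharp du\lesssim\Lambda$. The last $E$-integral, integrated against $M\varkappa\,du$, is also $\lesssim\Lambda$. To see this, use (3.6) where $|E-h(\emptyset)|\le1$ and (3.1) elsewhere.

Lemma 4.2 now gives $\|\mathfrak d\psi(s)\|^2\lesssim\varepsilon\Lambda n$. Since $\mathfrak d\ge\lambda$, also $\|\psi(s)\|^2\lesssim\Lambda n$. The Schwarz inequality completes the proof. $\square$

### 5.2 An observable that is constant along rays

We shall choose a function $O_\tau(S,\nu)$ with $|O|\le\|f\|_\infty$. It determines a gain term and a defect,
$$G_\tau(S)=2\pi\int\mu_{p_S}(e(p_S),\nu)\,O_\tau(S,\nu)\,d\nu,$$
$$\mathcal E_\tau(S,u)=\big(\partial_\tau-\tilde c(S+u)\big)O_\tau(S,\nu)+G_\tau(S+u).$$
Note that $|G_\tau(S)|\le\sigma_0(p_S)\|f\|_\infty$. From now on $\tau=\varepsilon s$.

**Lemma 5.2.** *One can choose $O$, symmetric in $S$, so that $G_\tau(\emptyset)=Kf_\tau(P)$ and*
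$$\sum_{s\in\{t_0,t\}}\big\langle|\psi^-|,|f_\tau(p_S-k)-O_\tau|\,|\psi^+|\big\rangle+\varepsilon\int_{t_0}^t\big\langle|\psi^-|,|\mathcal E_\tau|\,|\psi^+|\big\rangle\,ds\lesssim Ln\delta .\tag{5.3}$$

*Proof in case (ii).* Let $k^\flat$ be the point of the ray with coordinate $\max\{e(p_S),x_*\}$, and put $O_\tau=f_\tau(p_S-k^\flat)$. Then $G_\tau(S)=Kf_\tau(p_S)$. We use $\partial_\tau f_\tau=-\mathcal Lf_\tau$, (5.2) and Lemma 3.1. They show that both $|f_\tau(p_S-k)-O_\tau|$ and $|\mathcal E_\tau|$ are at most
$$C\|f_\tau\|\big(\lambda+|k-k^\flat|^{1/2}+|k-k^\flat|\big).$$

We have $|x-e(p_S)|\le C\langle k\rangle(r+\langle k\rangle)$, so (3.2) gives $|k-k^\flat|\le C\langle k\rangle$. Also
$$x-e(p_S)=h^+(S+u)-h^+(S)+O(\varepsilon|k|).$$
Using (3.2) again, the bound above is at most $C\|f_\tau\|\mathfrak d^+$. Lemmas 5.1 and 3.1 give (5.3).

*Proof in case (i).* Here we use no regularity of $f_\tau$ for $\tau<T$. The idea is to evaluate $f_\tau$ at the energy $\alpha_S=e(P)-\omega_S$ that exact conservation would give.

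For a unit vector $\vartheta$ and $\alpha\in\mathbb R$, let $V=V(\vartheta,\alpha)$ be the point of $\mathbb R_+\vartheta$ with $e(V)=\max\{\alpha,0\}$. Let $\tilde f_\tau(\vartheta,\alpha)$ solve
$$\partial_\tau\tilde f=i\zeta\cdot\nabla e(V)\tilde f-2\pi\int\mu_V(\alpha,\nu')\big[\tilde f(\vartheta',\alpha-\sigma'\omega)-\tilde f(\vartheta,\alpha)\big]d\nu',\qquad\tilde f_T=f(V).$$
This is the Feynman–Kac equation of a jump process with bounded rates and an imaginary potential. Hence $|\tilde f|\le\|f\|_\infty$. All jumps land in $\alpha>0$, and for $\alpha\ge0$ we have $\tilde f_\tau=f_\tau(V)$. Put
$$O_\tau(S,\nu)=\tilde f_\tau(\vartheta,\alpha_S-\sigma\omega).$$
Then $G_\tau(\emptyset)=Kf_\tau(P)$.

Write $p'=p_{S+u}=r\vartheta$, $V'=V(\vartheta,\alpha_{S+u})$ and $\Delta=\Delta(S+u)=e(p')-\alpha_{S+u}$. By (3.2),
$$|p'-V'|\le C\min\{|\Delta|/r,|\Delta|^{1/2}\}.$$
With (5.1) this gives $|f(p')-O_T|\le CL(\mathfrak d^++\mathfrak d^-)$. So Lemma 5.1 bounds the term $s=t$ in (5.3). The term $s=t_0=0$ vanishes.

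Next, (3.5) and (5.2) give $|\mathcal E_\tau|\le CL(\lambda+|\Delta|^{1/2})$. We claim that
$$\lambda+|\Delta|^{1/2}\le C\big[w(\Delta^+)^{1/2}+w(\Delta^-)^{1/2}+w(\Delta^+)^{1/2}w(\Delta^-)^{1/2}\big].$$
For $|\Delta|\le1$ this follows from the first part of (5.1). For $|\Delta|\ge1$, note that $|p'|^2\le C(|\Delta|+\lambda^{-2})$, because $|P|$ and $N$ are at most $\lambda^{-1}$. The second part of (5.1) then gives $|\Delta^\pm|\ge|\Delta|/2$, and the claim follows.

By (4.1) and Lemma 4.2, the integral term in (5.3) is therefore $\lesssim L\varepsilon(\sqrt{n/\eta}+n)\le2L\lambda n$. $\square$

### 5.3 The direct terms

For two functions of time $\varphi^\pm$ define
$$B_S(\varphi^-,\varphi^+)=\Big[f_\tau(p_S)\,\overline{\varphi^-}\varphi^+\Big]_{s=t_0}^{s=t}+\varepsilon\int_{t_0}^tG_\tau(S)\,\overline{\varphi^-}\varphi^+\,ds .$$
Integrate $B_S(\Psi^-(S),\Psi^+(S))$ over all $S$, and express $\Psi_{j+1}$ through $\psi$. The result is
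$$\Big[\langle\Psi^-,f_\tau(p_S)\Psi^+\rangle\Big]_{t_0}^t+\varepsilon\int_{t_0}^t\langle\Psi^-,G_\tau\Psi^+\rangle ds=B_\emptyset(\Psi_0^-,\Psi_0^+)+B^{\rm dir}+B^{\rm cr},\tag{5.4}$$
where
$$B^{\rm dir}=\sum_{j<N}\int_{|S|=j}B_{S+u}\big(\psi^-(S,u),\psi^+(S,u)\big)\,dS\,du,$$
$$B^{\rm cr}=\sum_{1\le j<N}j\int_{|S|=j-1}B_{S+u+v}\big(\psi^-(S+v,u),\psi^+(S+u,v)\big)\,dS\,du\,dv .$$

We have $\overline{\Psi_0^-}\Psi_0^+=e^{-\tau\tilde c(\emptyset)}$, which has modulus at most one. So (5.2) and $G_\tau(\emptyset)=Kf_\tau(P)$ give $|B_\emptyset|\le CL\lambda n$.

For the direct term we use
$$\partial_s\big(\overline{\psi^-}\psi^+\big)=-\varepsilon\tilde c(S+u)\,\overline{\psi^-}\psi^++i\lambda g(u)\big(\overline{\Psi^-(S)}\,\psi^+-\overline{\psi^-}\,\Psi^+(S)\big).$$
Multiply by $O_\tau$ and integrate by parts in time. Up to the errors bounded in (5.3), $B^{\rm dir}$ equals
$$\int_{|S|<N}dS\int d\nu\int_{t_0}^tds\;O_\tau(S,\nu)\int i\lambda g\,\big(\overline{\Psi^-(S)}\,\psi^+-\overline{\psi^-}\,\Psi^+(S)\big)J\,dx .$$

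The Laplace transform of $\lambda\int g\psi^\pm J\,dx$ is $\varepsilon\hat\Psi^\pm(S)\int\mu_{p_S}R_E^\pm(S+u)dx$. By (3.7) it differs from $\varepsilon\,\mathcal C_{p_S}(e(p_S),\nu)\hat\Psi^\pm(S)$ by
$$\lesssim\varepsilon\Lambda\,\Gamma(\nu)\,w_E^\pm(S)^{1/2}\,|\hat\Psi^\pm(S)| .$$
For fixed $S$ and $\nu$, apply the Schwarz inequality in time and (4.1). Then integrate over $\nu$ and $S$ and use Lemma 4.2. The total error is $\lesssim L\varepsilon\Lambda\sqrt{n/\eta}=L\lambda\Lambda n$.

Since $i(\mathcal C-\overline{\mathcal C})=2\pi\mu$, we conclude that
$$\Big|B^{\rm dir}-\varepsilon\int_{t_0}^t\langle\Psi^-,G_\tau\Psi^+\rangle\,ds\Big|\lesssim Ln\delta .\tag{5.5}$$
Here the sector $j=N$ was added at a negligible cost, by Lemma 4.2.

### 5.4 The crossing terms

By Lemma 3.1 and $\eta\ge\lambda^3$,
$$\varepsilon\sigma_0(p_S)\le C(\eta-\varepsilon\,\mathrm{Im}\,\Sigma^\pm)\le C/|R_E^\pm(S)| .$$
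Hence (4.1) and (3.1) bound the integrand of $B^{\rm cr}$ by $\lesssim L\,A^-(S+v,u)A^+(S+u,v)$, where
$$A^\pm(S,u)^2=\varepsilon M(u)\int\big(1+|R_E^\pm(S+u)|\big)|\hat\Psi^\pm(S)|^2dE .$$
For any positive weights $y^\pm$, which may depend on $S$, the Schwarz inequality gives
$$|B^{\rm cr}|\lesssim L\Big(N\!\int A^-(S+v,u)^2\frac{y^+(u)}{y^-(v)}\Big)^{1/2}\Big(N\!\int A^+(S+u,v)^2\frac{y^-(v)}{y^+(u)}\Big)^{1/2}.\tag{5.6}$$
The integrals run over $u$, $v$ and $S$ in all sectors. We show that each bracket is $\lesssim n\delta$.

Outside the standard model take
$$y^\pm(u)=b_{p_S,\,e(P)-\omega_S}(k)\big/w\big(\Delta^\pm(S+u)\big).$$
In the first bracket integrate over $u$ by Lemma 3.4, with $\alpha_1=E-\omega_S$ and $\alpha_2=h^+(\emptyset)-\omega_S$. This is allowed because $|h^\pm(\emptyset)-e(P)|\le C\lambda$. By Lemma 4.2 the bracket is
$$\lesssim\delta\int\|w(\Delta^-)^{1/2}\hat\Psi^-\|^2dE\lesssim n\delta .$$
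The second bracket is symmetric.

In the standard model Lemma 3.4 has the extra condition $|\alpha_1-\alpha_2|\le\omega/2$. We split the integral defining $A^\pm$ into a near part, $|E-h^\pm(\emptyset)|\le\omega/4$, and a far part. Lemma 4.2 gives $\int_{\rm far}\|\hat\Psi^\pm\|^2dE\lesssim n$. Recall that $\varepsilon N\le\delta$. We apply (5.6) to each combination with its own weights.

- If both parts are near, the preceding argument applies.
- If both are far, take $y^\pm=1$ and use (3.10).
- If $A^-$ is near and $A^+$ is far, take $y^-(v)=1/w(\Delta^-(S+v))$ and $y^+(u)=\langle k\rangle Z(k)$. In the first bracket the $u$-integral is $\lesssim1$ by (3.10). In the second, the $v$-integral is $\lesssim y^+(u)$ by (3.11). So both brackets are $\lesssim\varepsilon Nn$. The remaining combination is symmetric.

Thus $|B^{\rm cr}|\lesssim Ln\delta$ in all cases. Inserting this and (5.5) into (5.4) proves Proposition 2.2. $\square$

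## 6. Relaxation and diffusion

*Proof of Corollary 1.3.* Theorem 1.1(i) lets us replace $W$ by $F$ with an error $\lesssim\lambda^{1-\kappa}$. Let $V_T$ be the jump process with generator $K-\sigma_0$, and let $X_T=\int_0^TV_s\,ds$. Then
$$e^{T\mathcal L}f(P)=\mathbf E_P\,e^{-i\zeta\cdot X_T}f(V_T).$$
Also, $\hat\gamma_0(P+\xi/2,P-\xi/2)\to\hat\gamma_0(P,P)$ in $L^1$ as $\xi\to0$. It therefore suffices to show, for fixed $P\ne0$ and $a=a(P)$, that $(X_T/\sqrt T,V_T)$ converges in law to the product of a nondegenerate centered Gaussian and $\pi_a$.

The process lives on the spheres $e(V)=a+j\omega$, $j\ge0$, and $\pi_a$ is reversible for it. Put
$$I(V,x)=2\pi\int Q(V-U)^2\,\delta(x-e(U))\,dU .$$
The downward rate is $(\mathcal N+1)I(V,e(V)-\omega)$ and the upward rate is $\mathcal NI(V,e(V)+\omega)$. Let $|V|$ be large and $|x-e(V)|\le\omega$. Then $I\ge c/|V|$, since $Q^2\ge c$ on $1\le|k|\le2$. By (3.3), $|\partial_xI|\le C/|V|^2$.

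It follows that the probability of a downward jump tends to $(\mathcal N+1)/(2\mathcal N+1)>1/2$ as $j\to\infty$, uniformly on the spheres. It is also bounded below on each sphere with $j\ge1$. So the number of jumps needed to reach $j=0$ has an exponential moment. The mean holding time at level $j$ is $O(\sqrt{1+j})$.

The law of a jump from level $0$ dominates a fixed multiple of the uniform measure on level $1$. The process is therefore regenerative. By the preceding bounds, the duration of a cycle and the integral of $|V|$ over a cycle have finite second moments, and the duration has a density.

The displacement over a cycle has mean zero, by the symmetry $V\mapsto-V$. Its covariance is positive definite, because the holding times are independent exponentials given the sequence of velocities.

For a regenerative process with these properties, the law of $V_T$ converges in total variation to the invariant measure, and $X_T/\sqrt T$ converges to a centered Gaussian [A, Ch. VI]. Its covariance $2D_a$ is that of one cycle divided by the mean duration. To see that the two limits are independent, condition at time $T-s$, let $T\to\infty$, and then let $s\to\infty$. $\square$

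## 7. Breakdown at time $\lambda^{-3}$

The self-energy shifts the emission threshold by an amount of order $\lambda^2$. Just above the bare threshold, (1.1) predicts emission at the microscopic rate $\lambda^3$, while the true state is still bound. The spectrum near this threshold has been studied in [S2] and [M]. We prove what we need directly, by the usual reduction to the one-phonon sector.

*Proof of Theorem 1.2.* The modes with $\sigma=-$ decouple, and we omit them. Put $p_0=\sqrt{2\omega}$ and
$$s_0=\int\frac{Q(k)^2dk}{\omega+e(k)},\qquad s_1=\int\frac{Q(k)^2dk}{e(P_0-k)}\qquad(|P_0|=p_0).$$
The spherical average of $e(P_0-k)$ is $\omega+e(k)$. So Jensen's inequality gives $4b:=s_1-s_0>0$.

Let $e(P)=\omega+\varepsilon x$ with $x\in[b,2b]$, and let $E=\omega-\varepsilon(s_0+y)$ with $y\in[b,4b]$. All estimates below are uniform in $x$ and $y$. Let $H_j$ be the compression of $H(P)$ to states with at least $j$ phonons.

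On the sector with $j\ge2$ phonons, $h-E\ge j\omega/2$. Hence $H_2-E\ge c$, and $(H_2-E)^{-1}=(h-E)^{-1}+O(\lambda)$ in norm. With $U=P-k$, the Schur complement of $H_1-E$ on the one-phonon sector is
$$e(U)+\varepsilon(s_0+y)-\varepsilon\,a(h-E)^{-1}a^*+O(\lambda^3).$$
The diagonal part of $a(h-E)^{-1}a^*$ equals $s_0+O(\varepsilon+|U|)$. The exchange part has a kernel bounded by $C|Q(k)||Q(q)|$.

Put $\mathcal D=e(U)+\varepsilon y$. Then $\varepsilon|U|+\lambda^3\le C\lambda\mathcal D$. Also $(\int|Q\varphi|)^2\le C\langle\varphi,\mathcal D\varphi\rangle$, since $\int Q^2/\mathcal D\le C$. So the Schur complement lies between $(1-C\lambda)\mathcal D$ and $(1+C\lambda)\mathcal D$. It follows that $E$ is below the spectrum of $H_1$, and
$$\phi(y):=\langle g,(H_1-E)^{-1}g\rangle=s_1+o(1).$$
The function $\phi$ is convex, so $\phi'=o(1)$ on compact subsets of $(b,4b)$.

A second Schur complement gives
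$$\langle\Omega,(H(P)-E)^{-1}\Omega\rangle=\frac1{\varepsilon\,\big(x+s_0+y-\phi(y)\big)} .$$
This has a pole at $y=4b-x+o(1)$, with spectral weight $1/(1-\phi'(y))=1-o(1)$. Therefore
$$\inf_t|\langle\Omega,e^{-itH(P)}\Omega\rangle|=1-o(1).$$

Choose any pure state whose momentum is supported where $x\in[b,2b]$. Take a smooth $f$ with $0\le f\le1$, equal to $1$ for $|V|\le p_0/4$ and to $0$ for $|V|\ge p_0/2$. Then $\langle f,W_T\rangle_0=o(1)$ uniformly in $T$.

In the Boltzmann process the electron jumps at the rate
$$\sigma_0(P)=2\pi\int Q(P-U)^2\,\delta(\varepsilon x-e(U))\,dU\ge c\lambda .$$
After this jump $|V|\le C\lambda$, and no further jump is possible. Hence $\langle f,F_T\rangle_0\ge1-e^{-c\lambda T}$. $\square$
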